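# Polynomial bounds for torsion and isogenies of elliptic curves over number fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the torsion subgroup of an elliptic curve over a number field of degree $d$ has order at most $Cd^A$, with $C$ and $A$ absolute. We prove the same bound for the degrees of cyclic isogenies when $d$ is odd, and we settle the split Cartan case of Serre's uniformity question over all number fields. These results follow from one theorem: a cyclic isogeny between non-CM curves is, up to isogenies of small degree, Galois conjugate to its dual.

## 1. Introduction

Billerey [B] bounds the prime degrees of the isogenies of a given elliptic curve over a number field, and asks for bounds that are uniform in the curve. We prove bounds that depend only on the degree of the field and are polynomial in it.

Throughout, $K\subset\overline{\mathbf Q}$ is a number field of degree $d$, and "non-CM" means without complex multiplication over $\overline{\mathbf Q}$.

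**Theorem 1.** There are absolute constants $C,A$ such that $\#E(K)_{\rm tors}\le Cd^A$ for every elliptic curve $E/K$.

Say that $K$ *has a quadratic step* if it has subfields $k\subset k'$ with $[k':k]=2$. Fields of odd degree have no quadratic step. Nor do fields of degree at least 3 whose only proper subfield is $\mathbf Q$.

**Theorem 2.** There are absolute constants $C,A$ such that the following hold.

(a) If $K$ has no quadratic step, every cyclic isogeny of elliptic curves over $K$ has degree at most $Cd^A$.

(b) Let $K$ be arbitrary, $E/K$ non-CM, and $p>Cd^A$ prime. Then the image of $G_K$ in $\mathrm{Aut}(E[p])$ is not contained in the normalizer of a split Cartan subgroup, and $E$ has no cyclic $K$-isogeny of degree $p^2$.

(c) A non-CM curve with a cyclic isogeny of degree greater than $C$ over a quadratic field is a $\mathbf Q$-curve.

Let $\delta(E,E')\le\infty$ be the least degree of a $\overline{\mathbf Q}$-isogeny $E\to E'$. The main result is the following.

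**Theorem 3.** There is an absolute constant $A$ with the following property. Let $\phi:E\to E'$ be a cyclic $K$-isogeny of degree $N\ge3$ between non-CM curves, and put $B=(2d\log N)^A$. Then some $\sigma\in G_{\mathbf Q}$ satisfies
$$\delta(E^\sigma,E')\le B\qquad\text{and}\qquad\delta(E'^\sigma,E)\le B.$$

The exponent $A$ is not computed. The method does not exclude isogenies that are conjugate to their duals, such as those given by $X_0^+(N)(\mathbf Q)$. It does not treat the non-split Cartan case.

### Previous results

*Torsion.* Following Mazur and Kamienny, Merel [Me] bounded $\#E(K)_{\rm tors}$ in terms of $d$, and Yap [Y] has recently given another proof. The best general bounds known to me are exponential even for a single prime power. They are Oesterlé's $p\le(1+3^{d/2})^2$ (see [DKSS]) and Parent's $p^n\le129(5^d-1)(3d)^6$ [P1]. A polynomial bound is a well-known conjecture. It was known for integral $j$-invariants [HS], for rational $j$-invariants [CP], and within a fixed geometric isogeny class [Ge].

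*Isogenies.* Mazur [Ma] treated $K=\mathbf Q$. Momose [Mo] treated each quadratic field other than the imaginary ones of class number one. Under GRH, Larson and Vaintrob [LV] bounded the prime degrees over any fixed $K$ containing no Hilbert class field of an imaginary quadratic field. These bounds depend on $K$. Banwait and Derickx [BD] obtained bounds in terms of $d$ for certain isogeny characters, and record that the general problem is open for every $d>1$. Assuming Brumer's conjecture, Parent [P2] bounded by $O(p^5\log p)$ the height of quadratic points of $X_0(p)$ not coming from $X_0^+(p)(\mathbf Q)$. The split Cartan case over $\mathbf Q$ is due to Bilu and Parent [BP].

*A recent announcement.* Ţurcaş [Tu] deduces Serre uniformity in every degree from the Bombieri–Lang conjecture. He reports that on 7 December 2026 Alpöge announced, with proofs omitted, Vojta's conjecture and a form of Serre uniformity valid for $p\gg d^4$. That statement would imply Theorem 2(b),(c), the prime cases of Theorems 1 and 2(a), and some bound in terms of $d$ for cyclic non-CM isogenies. It concerns one prime at a time, and does not by itself give polynomial bounds for composite orders and degrees. I know the announcement only through [Tu], and nothing below depends on it.

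### Method

The isogeny gives a point $x\in X_0(N)$, whose height is large by the isogeny estimates. The finiteness theorem behind Merel's winding quotient gives a linear relation between the Hecke translates of the conjugates of $x$ (§6). We pair this relation with $x$ under the Néron–Tate pairing.

The functional equation splits the relation into a short sum and a long sum. The long sum has the right sign to be controlled by a version of Mumford's inequality [Mu] that is uniform in $N$ (§3). For the short sum we prove that distinct points of large height are almost orthogonal (§5). The term $\langle x,x\rangle$ is then too large to be cancelled.

Using independent maps to a Jacobian in this way goes back to Dem'janenko and Manin. Playing a height bound against isogeny estimates is the strategy of [BP] and [P2].

Implied constants are absolute.

## 2. Deduction of Theorems 1 and 2

Note that an inequality $N\le(2d\log N)^{O(1)}$ implies $N\ll d^{O(1)}$.

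**Proof of Theorem 1.** CM curves have integral $j$-invariant, so their torsion has order $O(d\log2d)$ by [HS]. Let $E$ be non-CM. It suffices to bound the order $N\ge3$ of a point $P\in E(K)$.

Apply Theorem 3 to $\phi:E\to E'=E/\langle P\rangle$. We get isogenies $\alpha:E'\to E^\sigma$ and $\beta:E\to E'^\sigma$ of degree at most $B$. The isogeny $\alpha$ is defined over a field $L\supset K\sigma(K)$ of degree at most $2d^2$.

Since $\mathrm{Hom}(E',E'^\sigma)\cong\mathbf Z$, we have $a\phi^\sigma\alpha=b\beta\hat\phi$ with $a,b$ coprime. Comparing degrees gives $a^2\mid\deg\beta$. So $a\alpha$ has degree at most $B^2$, and it maps $\ker\hat\phi\cong\mu_N$ into $\langle P^\sigma\rangle$, on which $G_L$ acts trivially. Hence $\mu_{N'}\subset L$ for some $N'\ge N/B^2$. Thus $N\le8d^4B^2$. ∎

**Proof of Theorem 2.** First let $E$ be non-CM. The group $\mathcal G=\{\sigma:\delta(E^\sigma,E)<\infty\}$ acts projectively on $V_q(E)$, and hence on its Bruhat–Tits tree, for each prime $q$. Each curve $F$ isogenous to $E$ defines a vertex $[F]$. We have $\sigma[F]=[F^\sigma]$, and the distance from $[F]$ to $[F']$ is $v_q(\delta(F,F'))$. The subgroup $G_K$ fixes the segment from $[E]$ to $[E']$ pointwise.

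(a) Suppose $N>B^{10}$, and take $\sigma$ from Theorem 3. There is a prime $q$ with $k>5u$, where
$$k=v_q(N),\qquad u=v_q\big(\delta(E^\sigma,E')\,\delta(E'^\sigma,E)\big).$$
Identify the segment with $[0,k]$. Its image under $\sigma$ traverses $[u,k-u]$ backwards. So $\sigma^{-1}$ acts on $[u,k-u]$ by $t\mapsto k+e-t$ for some $|e|\le u$. It therefore reverses a nondegenerate segment centred at $(k+e)/2$. The pointwise and setwise stabilizers of that segment contain $G_K$, and the first has index 2 in the second. So $K$ has a quadratic step.

(b) If $N=p>B$, then $\sigma$ reverses the edge from $[E]$ to $[E']$ in the $p$-tree. The group $\mathcal G$ has a finite orbit, so it fixes a point of the tree. This point must be the midpoint of that edge. Hence $E$ has at most one $K$-rational subgroup of order $p$. In the Cartan case, apply this over an extension of degree at most 2. For a cyclic $p^2$-isogeny, apply it to the middle curve.

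(c) If $N>B$, then $\sigma\notin G_K$, so $E$ is isogenous to its conjugate.

It remains to prove (a) for CM curves. Let the endomorphism rings of $E,E'$ have discriminants $f^2D,f'^2D$, with $D$ fundamental. The element $\beta=ff'\sqrt D$ lies in both rings, so it acts on the cyclic group $\ker\phi$ as an integer. Since $\sqrt D\notin K$, some element of $G_K$ conjugates $\beta$ to $-\beta$. So $2\beta$ kills $\ker\phi$, and $N\le4f^2f'^2|D|$. Both class numbers are at most $d$, so Siegel's theorem gives $N\ll d^6$. ∎

## 3. Green functions on $X_0(N)$

### Notation

We write $\int dv$ for the sum over the places of a sufficiently large number field $L$, with weights $[L_v:\mathbf Q_v]/[L:\mathbf Q]$.

- If $v$ is archimedean, put $1_v=1$, $\|a\|_v=(1+|a|_v^2)^{1/2}$ and $[m]_v=\log2m$.
- If $v$ is finite, put $1_v=0$, $\|a\|_v=\max(1,|a|_v)$ and $[m]_v=-\log|m|_v$.

Put $h(a)=\int\log\|a\|_v\,dv$ and $h(\infty)=0$. Define
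$$\lambda_v(a,b)=\log\frac{\|a\|_v\|b\|_v}{|a-b|_v}\ge0,\qquad\lambda_v(a,\infty)=\log\|a\|_v.$$
For $a\ne b$ we have $\int\lambda_v(a,b)\,dv=h(a)+h(b)$.

Let $N\ge3$ and $X=X_0(N)$, with Jacobian $J$ and Fricke involution $w$. The map $j:X\to\mathbf P^1$ has degree $\psi=N\prod_{p\mid N}(1+1/p)$. A noncuspidal point $x$ represents an isogeny $E_x\to E_{wx}$. Put $h(x)=h(j(x))$ and
$$c_v=[N]_v\log N,\qquad\text{so that}\qquad\int c_v\,dv\ll\log^2N.$$

Let $[x]\in J(\overline{\mathbf Q})\otimes\mathbf R$ be the class of $x-j^*(\infty)/\psi$. Let $\langle x,y\rangle$ be the Néron–Tate pairing of $[x]$ and $[y]$. By the Manin–Drinfeld theorem, cusps have class zero. Hence $x\mapsto[x]$ commutes with $w$ and with Hecke correspondences.

We use potential theory on $X(\mathbf C)$, or on the Berkovich curve over $\mathbf C_v$ [Th]. Identify points with Dirac masses, and normalize the Laplacian by $\mathcal L(-\log|f|)=\operatorname{div}f$. Then $\mathcal L\lambda_v(\cdot,b)=b-\omega_0$, where $\omega_0$ is the Fubini–Study probability measure or the Gauss point.

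Put $\omega=j^*\omega_0/\psi$. Let $G_v$ be the symmetric Green function with
$$\mathcal LG_v(\cdot,y)=y-\omega,\qquad\int G_v(\cdot,y)\,d\omega=1_v/(2\psi).$$
Comparing Laplacians and means gives
$$\sum_{y\in j^*(b)}G_v(x,y)=\lambda_v(j(x),b).\tag{1}$$

On disjoint divisors of degree zero, $G_v$ is Néron's local pairing. The sum of these local pairings is minus the Néron–Tate pairing (see [Z]). Apply this to $x-j^*(a)/\psi$ and $y-j^*(b)/\psi$ for general $a,b$, and use (1). For $x\ne y$ we get
$$\langle x,y\rangle=\frac{h(x)+h(y)}{\psi}-\int G_v(x,y)\,dv.\tag{2}$$

### Four local estimates

**Lemma 4.** The modular unit $U_m=\Delta(m\tau)/\Delta(\tau)$ on $X_0(m)$ satisfies
$$\log|U_m|_v=\log\|j(\tau)\|_v-\log\|j(m\tau)\|_v+O([m]_v).$$
In particular, an isogeny of degree $m$ changes $h(j)$ by $O(\log2m)$.

*Proof.* Let $v$ be finite, and let $\eta,\eta'$ be Néron differentials of semistable models of the two curves. The isogeny pulls $\eta'$ back to $a\eta$ with $|m|\le|a|\le1$. We have $U_m=(a/m)^{12}\Delta(E',\eta')/\Delta(E,\eta)$ and $|\Delta(E,\eta)|=\|j(E)\|^{-1}$, and likewise for $E'$.

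Let $v$ be archimedean, and let $I(\tau)$ be the largest imaginary part in $\mathrm{SL}_2(\mathbf Z)\tau$. Then $|\Delta(\tau)|(\operatorname{Im}\tau)^6\asymp I(\tau)^6/\|j(\tau)\|$, and $1/m\le I(m\tau)/I(\tau)\le m$.

The last assertion follows from the product formula. ∎

**Lemma 5.** For all $x,y$ and $v$, we have $G_v(x,y)\ge-O(c_v/\psi)$.

*Proof for finite $v$.* The pairs $(\mathrm{Tate}(q),\mu_N)$ with $|q|<1$ form an open disc around the cusp $\infty$. Let $\zeta$ be its boundary point. Let $i=-\log|q|$ on this disc and $i=0$ elsewhere, so that $\mathcal Li=\infty-\zeta$.

For every noncuspidal point $(E,C)$,
$$\sum_{t\mid N}\mu(t)\frac Nt\log\|j(E/C[N/t])\|=\varphi(N)\,\psi\, i,$$
where $\varphi$ is Euler's function. Indeed, both sides vanish if $|j(E)|\le1$. If $E=\mathrm{Tate}(q)$ and $C\cap\mu_N=\mu_c$, the left side is $-\log|q|\sum_t\mu(t)\gcd(c,N/t)^2$. The last sum is $\varphi(N)\psi$ if $c=N$, and zero otherwise.

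Put $U=\prod_{t\mid N}U_{N/t}^{\mu(t)N/t}$. Since $\sum_{t\mid N}N/t\ll\varphi(N)\log N$, Lemma 4 gives
$$-\frac{\log|U|}{\varphi(N)\psi}+\frac{\log\|j\|}{\psi}=i+O(c_v/\psi).$$
This determines the cuspidal divisor of $U$, and shows that the left side has Laplacian $\infty-\omega$. So the left side minus $i$ equals $G_v(\cdot,\zeta)$ up to a constant. As $G_v(\cdot,\zeta)$ has mean zero, it is $O(c_v/\psi)$ everywhere.

Finally, $G_v(\cdot,y)-G_v(\cdot,\zeta)$ has Laplacian $y-\zeta$, so it attains its minimum at $\zeta$. Hence
$$G_v(x,y)\ge G_v(x,\zeta)+G_v(\zeta,y)-G_v(\zeta,\zeta)\ge-O(c_v/\psi).$$

*Proof for archimedean $v$.* Put $\mathcal E(f)=\frac1{2\pi}\int|\nabla f|^2$. The measure $j^*\omega_0$ has absolutely bounded density with respect to hyperbolic measure. Selberg's bound $\lambda_1\ge3/16$ [S] therefore gives $\min_a\psi\int|f-a|^2d\omega\ll\mathcal E(f)$. Hence
$$\psi\int f^2\,d\omega\ll\mathcal E(f)\tag{3}$$
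for every Lipschitz function $f$ that vanishes on a set of measure at least $1/2$.

Fix $y$. Let $M$ be a median of $G_v(\cdot,y)$, and put $f=G_v(\cdot,y)-M$. We bound first $f$ and then $M$ from below.

For $s\ge0$ put $f_s=(-f-s)^+$ and $\Phi(s)=\int f_s^2d\omega$. Integration by parts gives
$$\mathcal E(f_s)=\int f_s\,d\omega=-\Phi'(s)/2.$$
By (3), $\Phi(0)\ll1$ and $\psi\Phi\ll-\Phi'$, so $\Phi(s)\ll e^{-c\psi s}$ for an absolute $c>0$. Thus for some $s\ll(\log N)/\psi$, both $\Phi(s)$ and $\omega\{f_s>0\}$ are at most $\psi^{-4}$.

Kato's inequality gives $\mathcal Lf_s\le\mathbf 1_{f_s>0}\,\omega$. So the trace $F=j_*f_s$ satisfies $\mathcal LF\le\nu$, where $0\le\nu\le\omega_0$ and $\nu$ has mass at most $\psi^{-4}$. By Cauchy–Schwarz,
$$F(a)\le\int F\,d\omega_0+\int\lambda_v(a,\cdot)\,d\nu\ll1/\psi.$$
Since $f_s\le F\circ j$, we obtain $f\ge-O((\log N)/\psi)$.

Now suppose $M=-a/\psi$ with $a>0$. By (1) and the bound just proved,
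$$f(x)\le\lambda_v(j(x),j(y))+a+O(\log N).$$
Also $\omega_0\{\lambda_v(\cdot,b)>s\}=e^{-2s}$. The function $\min(f^+,s)$ has energy at most $s$, so (3) gives $\omega\{f>s\}\ll1/(\psi s)$. Integrating these tail bounds yields
$$\psi\int f^+d\omega\ll\log\big(\psi(a+\log N)\big).$$
The left side is at least $a$, because $G_v(\cdot,y)$ has positive mean. Hence $a\ll\log N$. ∎

By (2), Lemma 5 gives a uniform Mumford inequality:
$$\langle x,y\rangle\le\frac{h(x)+h(y)+O(\log^2N)}{\psi}\qquad(x\ne y).\tag{4}$$
It also gives a Schwarz lemma.

**Lemma 6.** Let $x\ne y$ be noncuspidal. Let $f\ne0$ be a rational function on $X$ over $\mathbf C_v$ with $f(y)=0$. Suppose $|f|\le M\|j\|^k\|j\circ w\|^{k'}$ everywhere, for integers $k,k'\ge0$. Then
$$G_v(x,y)\le\log\frac{M\|j(x)\|^k\|j(wx)\|^{k'}}{|f(x)|}+O((k+k')c_v).$$

*Proof.* Multiplying $f$ by $U_N^{k'}$ and using Lemma 4, we may assume $k'=0$. The divisor $D=\operatorname{div}f+kj^*(\infty)$ is then effective, has degree $k\psi$, and contains $y$. The nonnegative function $\log(M\|j\|^k/|f|)$ equals $G_v(\cdot,D)$ plus a constant. Taking means shows that the constant is at least $-k1_v/2$. Now apply Lemma 5 to each point of $D-y$. ∎

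In particular,
$$G_v(x,y)\le\min\{\lambda_v(j(x),j(y)),\ \lambda_v(j(wx),j(wy))\}+O(c_v).\tag{5}$$

**Lemma 7.** For each noncuspidal $x\in X(\overline{\mathbf Q})$ there are numbers $\kappa_v\ge0$, with
$$\int\kappa_v\,dv\ll N^{-1/3}(h(x)+\log^2N),$$
that have the following property. Suppose there is a cyclic isogeny $E_x\to E_y$ of degree $m>1$, and $\log|j(x)|_v>20m\,1_v$. Then $G_v(x,y)\le\kappa_v+O(c_v+[m]_v)$.

*Proof.* Put $\kappa_v=\sum_{\mathfrak c}(G_v(x,\mathfrak c)+Cc_v/\psi)$. The sum is over the $O(N^{2/3})$ cusps, and $C$ is chosen to make each term nonnegative. Since $\langle x,\mathfrak c\rangle=0$, formula (2) gives the bound for $\int\kappa_v\,dv$.

Let $\Omega\subset X(1)$ be the disc $|q|<r$, where $r=1$ for finite $v$ and $r=e^{-2\pi}$ otherwise. Each component of $j^{-1}\Omega$ is a unit disc with a coordinate $t$ such that $t^e=q/r$, where $e\le N$. Let $g$ be the Dirichlet Green function of $j^{-1}\Omega$. It is zero for points in different components.

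On $j^{-1}\Omega$, the function $(G_v-g)(\cdot,y')$ has Laplacian $-\omega$. The Green potential of $\omega$ there is $1/\psi$ times the pullback of that of $\omega_0$ on $\Omega$, so it is $O(1_v/\psi)$. Lemma 5 and the minimum principle give $G_v-g\ge-O(c_v/\psi)$. Taking $y'$ to be the cusp in the component of $x$, we get
$$-\log|t_x|\le\kappa_v+O(c_v).$$

We have $q_y=\zeta q_x^{a/b}$, where $ab=m$ and $\zeta^b=1$. If $a=b$, then $\zeta\ne1$, because the isogeny is cyclic. The hypothesis on $j(x)$ therefore gives
$$|q_x-q_y|\ge\exp(-O([m]_v))\max(|q_x|,|q_y|).$$
It also shows that $j(x),j(y)\in\Omega$, with $|q_x|,|q_y|\le r^2$ in the archimedean case.

By (1), the sum of $(G_v-g)(x,y')$ over the fibre of $j$ through $y$ is $O(1_v)$. Hence $G_v(x,y)\le g(x,y)+O(c_v)$. This finishes the proof if $x,y$ lie in different components. Otherwise, factoring $t_x^e-t_y^e$ in the last display gives
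$$g(x,y)\le-\log|t_x-t_y|+O(1_v)\le-\log|t_x|+O(c_v+[m]_v).\qquad∎$$

## 4. An auxiliary polynomial

Let $T\ge2$. A polynomial over $\mathbf Q$ has *size at most $T$* if it equals $f/c$, with $f$ integral and $c$ a positive integer, where $\deg f$, $\log c$ and the logarithms of the absolute values of the coefficients of $f$ are at most $T$. A closed subset of affine space has size at most $T$ if it is given by a list of at most $T$ integral polynomials of size at most $T$.

We use the following standard facts. The number of variables is bounded, and all inputs have size at most $T$.

**(F1)** The $\mathbf Q$-irreducible components of a closed set, and the closure of its image under a polynomial map, have size and degree $T^{O(1)}$. There are $T^{O(1)}$ components. Monic or primitive integral factors of a polynomial have size $T^{O(1)}$.

**(F2)** If $f$ vanishes on the common zeros of the $f_i$, then $f^e=\sum a_if_i$, where $e$ and the sizes of the $a_i$ are $T^{O(1)}$.

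**(F3)** Let $S\subset W$ be irreducible, of dimensions $s<r$. There is a finite map $(Y_1,\dots,Y_r):W\to\mathbf A^r$ of size $T^{O(1)}$ such that $Y_{s+1},\dots,Y_r$ vanish on $S$.

Fact (F1) follows from the arithmetic Bézout theorem, the height bounds for projections, and Gelfond's inequality; equations are read off from Chow forms. Fact (F2) is the arithmetic Nullstellensatz. For both, see [KPS]. Fact (F3) follows from the usual proof of Noether normalization for a chain of ideals. That proof has boundedly many steps, each using (F1) and a linear change of variables with integer coefficients $T^{O(1)}$.

Write $Y'=(Y_1,\dots,Y_s)$ and $Y''=(Y_{s+1},\dots,Y_r)$, where $0\le s<r\le4$.

**Lemma 8.** There are absolute constants $c_0,C_0>0$ with the following property. Let $Q\in\mathbf Q[Y][U]$ be irreducible, monic of degree $n$ in $U$, and of size at most $T$. Write
$$Q(Y',0,U)=U^aR(Y',U),\qquad R(Y',0)\ne0.$$
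Let $e,M\le T$ be positive integers. Suppose that the roots of $Q$ are locally holomorphic in $Y$ outside a hypersurface of degree at most $e$, and that $a\le c_0(eM)^{-r}n$.

Let $k\ge T^{C_0}$ be an integer, and put $m=Mk$. Then there is a nonzero $F\in\mathbf Z[Y,U]$ of size $k^{O(1)}$, with $\deg_YF\le k$ and $\deg_UF<n$, such that the remainder of $R^{2nm}F$ modulo $Q$ has all its coefficients in the ideal $(Y'')^m$.

*Proof.* The condition on $F$ is a linear system over $\mathbf Q$ with $k^{O(1)}$ unknowns and coefficients of size $k^{O(1)}$. By Cramer's rule, it suffices to find a nonzero complex solution. The constants in the growth estimates below may therefore depend on all the data.

Substitute $Y'=\xi'$ and $Y''=t\cdot(1,\xi'')$, with $\xi=(\xi',\xi'')\in\mathbf C^{r-1}$. Membership in $(Y'')^m$ becomes divisibility by $t^m$. The equation of the hypersurface becomes a power of $t$ times a polynomial $D(\xi,t)$ of degree at most $2e$, with $D(\xi,0)\not\equiv0$. For small $c>0$, the polynomial $D$ has no zero on
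$$\Omega=\{(\xi,t):|t|<c\,|D(\xi,0)|(1+|\xi|)^{-2e}\},$$
and $|t|<1$ there.

The germs of roots of $Q$ form an unramified covering of $\Omega\setminus\{t=0\}$. Each connected component defines a monic factor of $Q$ whose coefficients extend holomorphically to $\Omega$. The limits of its roots as $t\to0$ are locally holomorphic in $\xi$, and are analytic continuations of one another. So either all of these limits vanish identically, or none does. Thus $Q=Q_0Q_1$ on $\Omega$, with $Q_0|_{t=0}=U^a$ and $Q_1|_{t=0}=R$.

For $0\le i<a$, put
$$p_i=\sum_{Q_0(g)=0}g^iF(Y,g).$$
This is holomorphic on $\Omega$ and bounded by a constant times $(1+|\xi|)^{2k}$. Multiply its coefficient of $t^\nu$ by $D(\xi,0)^\nu$. By Cauchy's estimate, the Riemann extension theorem and Liouville's theorem, the product is a polynomial in $\xi$ of degree at most $2k+2e\nu$.

Requiring $t^{2m}\mid p_i$ for all $i$ therefore imposes at most $2am(7em)^{r-1}$ linear conditions. There are at least $nk^r/24$ unknowns. So a nonzero $F$ exists if $c_0$ is small.

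For general $\xi$, the roots $g$ are Puiseux series in $t$, each with denominator at most $n$. The discriminant of $Q$ has order at most $k$ in $t$. Inverting the Vandermonde matrix of the roots of $Q_0$ shows that $F(Y,g)$ has order at least $2m-k/2$ at each of them. At each root of $Q_1$, the series $R(Y',g)$ has order at least $1/n$.

So $R^{2nm}F$ has order at least $2m-k/2$ at every root of $Q$. Inverting the full Vandermonde matrix shows that the coefficients of the remainder have order at least $2m-k\ge m$. ∎

## 5. Almost orthogonality

**Proposition 9.** There is an absolute constant $A_1$ with the following property. Let $T\ge2\log N$, and let $x\ne y$ be noncuspidal non-CM points of $X(\overline{\mathbf Q})$. Put
$$(E_1,E_2,E_3,E_4)=(E_x,E_{wx},E_y,E_{wy}),\qquad j_a=j(E_a).$$
Suppose that $H/2\le h(j_a)\le2H$ for all $a$, and that
$$\min\big(N,\ H,\ \max\{\delta(E_1,E_4),\delta(E_2,E_3)\}\big)>T^{A_1}.\tag{6}$$
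Then $\langle x,y\rangle\ge-H/T$.

The idea is as follows. Where $x$ and $y$ are close, their two isogenies induce the same map on $\ell$-torsion. This singles out a proportion $O(1/\ell)$ of the branches of a covering of level $\ell$. Lemma 8 shows that so few branches can account for only a small part of the height. If the auxiliary polynomial vanishes at our point, we pass to a subvariety.

*Proof.* A non-CM point $x$ is determined by $(j(x),j(wx))$. Replacing $(x,y)$ by $(wx,wy)$ if necessary, we may assume $j_1\ne j_3$.

Choose coordinates $z_a=j_a$ or $z_a=1/j_a$, making the same choice for $a=1,3$ and the same choice for $a=2,4$. There are four such charts. In a given chart, put
$$P=(z_a)\in\mathbf A^4(\overline{\mathbf Q}),\qquad\mathcal D=\{z_1=z_3,\ z_2=z_4\}.$$
Then $P\notin\mathcal D$. Let $\mathcal V$ be the set of places where $|z_a(P)|_v\le1+1_v$ for all $a$. For a closed set $S\subset\mathcal D$ with equations $f_i$, define
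$$\lambda_v(S)=\min_i\log^+|f_i(P)|_v^{-1},\qquad\theta_v(S)=\min\{G_v(x,y)^+,\lambda_v(S)\},\qquad I(S)=\int_{\mathcal V}\theta_v(S)\,dv.$$

By (5), at each place either $G_v(x,y)\ll c_v$, or there is a chart with $v\in\mathcal V$ and $G_v(x,y)\le\theta_v(\mathcal D)+O(c_v)$. By (2), it suffices to apply the following claim in each chart, with $W=\mathbf A^4$, $S=\mathcal D$, and $8T$ in place of $T$.

**Claim.** For each $(r,s)$ there is a constant $A(r,s)$ with the following property. Let $T\ge2\log N$, and suppose (6) holds with exponent $A(r,s)$. Let $W\ni P$ and $S\subset W\cap\mathcal D$ be closed sets of size at most $T$, with $\dim W\le r$ and $\dim S\le s$. Then $I(S)\le H/T$.

We use lexicographic induction on $(r,s)$, choosing $A(r,s)$ last. An *error of size $Z$* is a function $\varepsilon_v\ge0$ with $\int\varepsilon_v\,dv\le Z$. It may change from line to line. We also write $j_a$ and $E_a$ for the corresponding function and family of curves on $\mathbf A^4$.

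**Step 1. Reductions.** Suppose $f$ has size $T^{O(1)}$ and vanishes on $S$. By (F2),
$$-\log|f(P)|_v\ge T^{-O(1)}\lambda_v(S)-\varepsilon_v\qquad(v\in\mathcal V),\tag{7}$$
with an error of size $T^{O(1)}$. Taking $f=1$ settles the case $S=\emptyset$.

Replace $W$ by a $\mathbf Q$-component through $P$, and add its equations to those of $S$. This does not change $\lambda_v(S)$.

Let $S_i$ be the components of $S$. Consider the products formed by taking one equation of each $S_i$. They span a space of dimension $T^{O(1)}$. Apply (7) to a basis chosen among them, and express the others in this basis by Cramer's rule. This gives
$$\lambda_v(S)\le T^{O(1)}\sum_i\lambda_v(S_i)+\varepsilon_v.$$
After replacing $T$ by a fixed power, we may thus assume that $W$ and $S$ are $\mathbf Q$-irreducible, of dimensions $r>s\ge0$.

No coordinate is constant on a complex component of $W$. Otherwise (F1) would give $h(j_a(P))\le T^{O(1)}$, contrary to (6).

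**Step 2. Isogenies on $W$.** Write $a\sim b$ if some modular equation $\Phi_m(j_a,j_b)=0$ holds on $W$. This is an equivalence relation. Comparing degrees gives $m\le T^{O(1)}$.

By (6), we have $1\not\sim2$ and $3\not\sim4$, and we cannot have both $1\sim4$ and $2\sim3$. Two cases remain.

- **(I)** Some index is alone in its class.
- **(II)** The classes are $\{1,3\}$ and $\{2,4\}$. Then $\Phi_{m_0}(j_1,j_3)=0$ on $W$, and $m_0>1$ because $j_1(P)\ne j_3(P)$.

Suppose we are in case (II) and $j_1=\infty$ on $S$. Apply (7) to $z_1=1/j_1$ at the places where $\log|j_1(P)|_v\le20m_01_v$, and apply Lemma 7 at the other places. This gives $I(S)\ll N^{-1/3}H+T^{O(1)}$, which suffices. We exclude this situation from now on.

**Step 3. A projection.** Choose $Y=(Y',Y''):W\to\mathbf A^r$ as in (F3). There is a hypersurface of degree $e\le T^{O(1)}$ in $\mathbf C^r$ over whose complement $Y$ is an unramified covering and no $j_a$ takes the values $0,1728,\infty$. Let $W^\circ$ be the preimage of this complement.

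The set $S$ is a component of $W\cap\{Y''=0\}$. Choose a polynomial $b$ of size $T^{O(1)}$ that vanishes on $S$ but not identically on any other component. Fix a general $\eta\in\mathbf C^s$, and put $Z=Y^{-1}(\eta,0)$. Then:

- $\#Z\le T^{O(1)}$;
- $b\ne0$ at each point of $Z\setminus S$;
- in case (II), $j_1\ne\infty$ at each point of $Z\cap S$.

**Step 4. Monodromy.** We show that for all primes $\ell$ outside a set of cardinality $T^{O(1)}$, the monodromy of each component of $W^\circ$ on the groups $E_a[\ell]$ maps onto $\prod\mathrm{PSL}_2(\mathbf F_\ell)$. The product has one factor for each class of indices.

Restrict to a component $C$ of the preimage of a very general line in $\mathbf C^r$. On $C$ the $j_a$ are nonconstant, and they satisfy only the modular equations that hold on $W$. Each representation $\rho_a:\pi_1(C)\to\mathrm{PSL}_2(\mathbf Z)$ has image of index at most $\deg j_a\le T^{O(1)}$. For $\ell\ge5$, proper subgroups of $\mathrm{PSL}_2(\mathbf F_\ell)$ have index at least $\ell$. So $\rho_a$ is surjective modulo every $\ell>T^{O(1)}$.

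Next we bound the matrices of a set of generators. The curve $C$ is a covering of degree $T^{O(1)}$ of a line with at most $e$ punctures. By Schreier's construction, $\pi_1(C)$ is generated by loops that consist of $T^{O(1)}$ lifts of straight segments. On each lift, either $j_a$ is always real, or it is real at $T^{O(1)}$ points. The latter count follows from the Milnor–Thom bound for the isolated points of a real algebraic set.

Along a generator, the period of $E_a$ thus crosses $T^{O(1)}$ triangles of the modular tessellation. So the matrices of the generators have entries at most $\exp(T^{O(1)})$.

Let $a\not\sim b$. There is no nonzero rational intertwiner between $\operatorname{Ad}\rho_a$ and $\operatorname{Ad}\rho_b$. Indeed, such an intertwiner would make $\rho_a$ and $\rho_b$ conjugate in $\mathrm{PGL}_2(\mathbf Q)$. The two rational homology local systems would then be isomorphic on a double cover of $C$. But non-isotrivial elliptic schemes with isomorphic rational homology local systems are isogenous [D, §4.4].

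The linear system for an intertwiner therefore has a nonzero $9\times9$ minor, of absolute value at most $\exp(T^{O(1)})$. Exclude its prime divisors. Every automorphism of $\mathrm{PSL}_2(\mathbf F_\ell)$ comes from $\mathrm{PGL}_2(\mathbf F_\ell)$, so Goursat's lemma shows that $(\rho_a,\rho_b)$ is surjective modulo $\ell$. Finally, a subgroup of a product of nonabelian finite simple groups that surjects onto each pair of factors is the whole product. This proves the assertion.

**Step 5. A function of level $\ell$.** Let $\ell>\max(T,7)$ be a prime allowed by Step 4. We require that $\ell\nmid N$, and that $\ell>4m$ for every degree $m$ occurring in Step 2. Only $T^{O(1)}$ primes are excluded. From now on, the notation $T^{O(1)}$ is reserved for bounds independent of $\ell$.

Consider a curve $E$ in short Weierstrass form, with coefficients $a_4,a_6$ and coordinate $z$. Put $D=4a_4^3+27a_6^2$ if $z=j$, and $D=a_4^3$ if $z=1/j$. To a nonzero $\ell$-torsion point with abscissa $t$, attach the three Weber values
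$$a_4a_6t/D,\qquad a_4^2t^2/D,\qquad a_6t^3/D.$$
For a basis $\beta:\mathbf F_\ell^2\to E[\ell]$, let $\Xi(E,\beta)$ be the vector consisting of the Weil pairing of $\beta$ and the Weber values of all $\beta(c)$, indexed by $c\ne0$. This vector is independent of the model. If $z=1/j$, it has a limit as $\tau\to i\infty$.

*The vector $\Xi$ determines $\beta$ up to a group $\Gamma_\tau$ of order at most $2\ell$.*

For $\tau$ in the upper half-plane, take $\Gamma_\tau=\mathrm{Aut}(E_\tau)$. The Weber values determine each point up to $\mathrm{Aut}(E_\tau)$. A single automorphism then works for all points, because $\mathbf F_\ell^2$ is not a union of six proper subspaces.

For $\tau=i\infty$, take $\Gamma_\tau$ to be $\pm$ the unipotent group fixing the point $1/\ell$. The limit of $\wp((c_1\tau+c_2)/\ell)+\pi^2/3$ is $\pi^2/\sin^2(\pi c_2/\ell)$ if $c_1\equiv0$, and zero otherwise. So the Weber values determine $\beta^{-1}(1/\ell)$ up to sign, and the Weil pairing determines $\det\beta$.

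Now let $\iota:E_1[\ell]\to E_2[\ell]$ range over the isomorphisms that raise the Weil pairing to the power $N$. For a linear form $L$, put
$$u_\iota=\prod_\beta\Big(1+L\big(\Xi(E_1,\beta),\Xi(E_2,\iota\beta)\big)\Big).$$
Define $u'_{\iota'}$ in the same way from $E_3,E_4$.

Regarded as a polynomial in the coefficients of $L$, this product determines the multiset of pairs of vectors, by unique factorization. At a point of $Z\cap S$, choose periods $\tau_1=\tau_3$ and $\tau_2=\tau_4$. Then $u_\iota-u'_{\iota'}$ is a nonzero polynomial in $L$ unless $\iota'\in\Gamma_{\tau_2}\iota\Gamma_{\tau_1}$. We can therefore fix $L$, with integer coefficients at most $\ell^{O(1)}$, so that at every point of $Z\cap S$,
$$u_\iota=u'_{\iota'}\quad\Longrightarrow\quad\iota'\in\Gamma_{\tau_2}\,\iota\,\Gamma_{\tau_1}.\tag{8}$$

The $\ell$-division polynomial is weighted homogeneous, with leading coefficient $\ell$ and size $\ell^{O(1)}$. Also $a_4^3/D$ and $a_6^2/D$ are fixed polynomials of degree at most one in $z$. So at every point and every place,
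$$|u_\iota|_v\le\exp(\varepsilon_v)\,(\|z_1\|_v\|z_2\|_v)^{\ell^4},\tag{9}$$
with an error of size $\ell^{O(1)}$ that depends only on the place of $\mathbf Q$ below $v$.

Taking $\iota$ to be induced by the universal $N$-isogeny defines a rational function $u$ on $X$. Multiply $u-u(y)$ by $j_a^{\ell^4}$ for each $a\in\{1,2\}$ with $z_a=1/j_a$, and apply Lemma 6. By (9),
$$G_v(x,y)\le-\log|u(x)-u(y)|_v+\varepsilon_v\qquad(v\in\mathcal V),\tag{10}$$
with an error of size $\ell^{O(1)}$. (If $u(x)=u(y)$, this is vacuous.)

For an integer $c$, put
$$g_{\iota,\iota'}=u_\iota-u'_{\iota'}+cb,\qquad\Psi(z,U)=\prod_{\iota,\iota'}(U-g_{\iota,\iota'}).$$
The coefficients of $\Psi$ are rational functions over $\mathbf Q$, and by (9) they are polynomials. Choose $|c|\le\ell^{O(1)}$ so that $\Psi(p,0)\ne0$ for all $p\in Z\setminus S$. Applying (9) on unit polydiscs shows that $\Psi$ has size $\ell^{O(1)}$. The number
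$$g(P)=u(x)-u(y)+cb(P)$$
is a root of $\Psi(P,U)$.

The norm of $\Psi$ under $Y:W\to\mathbf A^r$ is a monic polynomial in $\mathbf Q[Y][U]$. It vanishes at $P'=(Y(P),g(P))$. Let $Q$ be a monic irreducible factor that vanishes at $P'$. By (F1), $Q$ has size $\ell^{O(1)}$. Its roots are locally holomorphic outside the hypersurface of Step 3, whose degree $e$ does not depend on $\ell$. Define $n,a,R$ as in Lemma 8.

**Step 6. We have $a\ll n/\ell$.** Let $Y$ tend to $(\eta,0)$ along a sequence outside the hypersurface. At least $a$ roots of $Q$ tend to zero.

The roots of each complex irreducible factor of $Q$ come from one monodromy orbit of triples $(p,\iota,\iota')$, with $p\in W^\circ$ above $Y$. As germs, they all arise equally often from this orbit. So it suffices to fix $p$ and an orbit of pairs $(\iota,\iota')$ under $\pi_1(W^\circ,p)$, and to show that $g_{\iota,\iota'}\to0$ for a proportion $O(1/\ell)$ of that orbit.

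After passing to a subsequence, $p$ converges to a point of $Z$. If the limit is not in $S$, no $g_{\iota,\iota'}$ tends to zero, by the choice of $c$.

Suppose the limit is in $S$. Choose period bases so that $\tau_1,\tau_3$ have the same limit, and so do $\tau_2,\tau_4$. After passing to a further subsequence, the orbits are constant in these bases. If $g_{\iota,\iota'}\to0$, then (8) gives
$$\iota'=\gamma_2\,\iota\,\gamma_1\qquad\text{for some }\gamma_i\in\Gamma_{\tau_i}.\tag{11}$$
This condition is insensitive to signs.

In case (I), Step 4 lets us multiply one of $\iota,\iota'$ on one side by an arbitrary element of $\mathrm{SL}_2(\mathbf F_\ell)$ while fixing the other, up to signs. At most $4\ell^2$ of the $\ell^3-\ell$ choices satisfy (11).

In case (II), let $\alpha$ be the integral matrix of the cyclic isogeny $E_1\to E_3$. The limit of $\tau_1$ is finite, so we may assume $\alpha$ is constant along the sequence. In the limit it is an endomorphism of $E_{\tau_1}$.

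By Step 4, the monodromy contains $(\gamma,1,\alpha\gamma\alpha^{-1},1)$, up to signs, for every $\gamma\in\mathrm{SL}_2(\mathbf F_\ell)$. Condition (11) for the translated pair reads
$$\gamma^{-1}(\gamma_1\alpha)\gamma=\iota^{-1}\gamma_2^{-1}\iota'\alpha.$$
The endomorphism $\gamma_1\alpha$ has cyclic kernel of order $m_0>1$, so it is not an integer. Its discriminant lies in $[-4m_0,-1]$ and is therefore nonzero modulo $\ell$. Its centralizer in $\mathrm{SL}_2(\mathbf F_\ell)$ thus has at most $\ell+1$ elements. There are at most $12\ell$ pairs $(\gamma_1,\gamma_2)$, so at most $12\ell(\ell+1)$ elements $\gamma$ qualify. This proves $a\ll n/\ell$.

**Step 7. Conclusion.** Let $M$ be the integer part of a large fixed power of $T$, to be specified below. Choose $\ell\ge eM$ as in Step 5, bounded by a fixed power of $T$, and so large that $a\le c_0(eM)^{-r}n$. Let $k$ be a large fixed power of $\ell$, put $m=Mk$, and take $F$ from Lemma 8. All errors below have size $k^{O(1)}$, which is bounded by a fixed power of $T$.

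Suppose $F(P')=0$. The resultant $\operatorname{Res}_U(F,Q)$ is then a nonzero polynomial of size $k^{O(1)}$ that vanishes at $Y(P)$. Adding it to the equations of $W$ and $S$ lowers $\dim W$ and leaves $I(S)$ unchanged. The induction hypothesis finishes this case.

Suppose $F(P')\ne0$. Put $S^-=S\cap\{R(Y',0)=0\}$. Since $Y':S\to\mathbf A^s$ is finite, $\dim S^-<s$. For $v\in\mathcal V$, put
$$\nu_v=\min\big\{\theta_v(S),\ \log^+|g(P)|_v^{-1},\ \log^+|Y_i(P)|_v^{-1}\ (i>s)\big\}.$$
By (10), and by (7) applied to $b$ and to $Y''$,
$$\theta_v(S)\le T^{O(1)}\nu_v+\varepsilon_v.\tag{12}$$

Evaluating the remainder in Lemma 8 at $P'$ gives
$$2nm\log|R(P')|_v+\log|F(P')|_v\le-m\nu_v+\varepsilon_v.$$
So either $\log|F(P')|_v\le-m\nu_v/2+\varepsilon_v$, or $\log|R(P')|_v\le-\nu_v/(4n)$. In the second case $\theta_v(S^-)\ge\nu_v/(4n)-\varepsilon_v$, because $U$ divides $R(Y',U)-R(Y',0)$. In both cases,
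$$\nu_v\le\frac2m\log^+|F(P')|_v^{-1}+4n\,\theta_v(S^-)+\varepsilon_v.\tag{13}$$

By the product formula,
$$\int\log^+|F(P')|_v^{-1}dv\le k\sum_ih(Y_i(P))+n\,h(g(P))+k^{O(1)}\le kT^{O(1)}H.$$
For the last inequality, note that $n\,h(g(P))\le\ell^{O(1)}H\le kH$ by the choice of $k$, and $k^{O(1)}\le H$ by (6).

Integrating (12) and (13) now gives
$$I(S)\le T^{O(1)}\Big(\frac HM+n\,I(S^-)\Big)+k^{O(1)}.$$
The factor $T^{O(1)}$ is independent of $M$, $\ell$ and $k$. Choose $M$ so that the first term is at most $H/(3T)$. The induction hypothesis for $S^-$, with a large fixed power of $k$ in place of $T$, bounds the second term by $H/(3T)$. The last term is at most $H/(3T)$ once $A(r,s)$ is large. This proves the claim and the proposition. ∎

**Corollary 10.** Let $N$ be sufficiently large, and let $x$ be a noncuspidal non-CM point with $h=h(x)\ge N^{1/3}$. Then $\langle x,x\rangle\ge h/20$.

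*Proof.* The curve $X_0(23)$ has genus 2, and $j$ has degree 24 on it. So $\langle z,z\rangle$ is a height attached to a divisor of degree 4. Hence $\langle z,z\rangle=(1/6+o(1))h(z)$ as $h(z)\to\infty$.

Let $x'\in X_0(23N)$ lie above $x$, and let $z$ be its image in $X_0(23)$. By functoriality, $\langle z,z\rangle$ is the sum of $\langle x',y'\rangle$ over the points $y'$ above $z$. These points are distinct, and their number is $1/24$ of the degree of $j$ on $X_0(23N)$. Applying (4) at level $23N$ gives
$$\langle x',x'\rangle\ge\langle z,z\rangle-\frac{2h+O(\log^2N)}{24}=\Big(\frac1{12}-o(1)\Big)h.$$

There are $n_0\le24$ points above $x$, and $n_0\langle x,x\rangle=\sum\langle x',x''\rangle$, summed over ordered pairs of them. For $x'\ne x''$ we have $\delta(E_{x'},E_{wx''})=23N$. So Proposition 9 at level $23N$, with $T=2\log(23N)$, gives $\langle x',x''\rangle\ge-o(h)$. The result follows. ∎

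## 6. A relation in the Mordell–Weil group

Let $R_n$ be the set of integral matrices of determinant $n$ whose lower left entry is divisible by $N$. Define the correspondence
$$\mathcal T_n(\tau)=\sum_{\gamma\in\Gamma_0(N)\backslash R_n}\gamma\tau.$$
It sends $(E,C)$ to the sum of the pairs $(F,C')$ equipped with an isogeny $F\to E$ of degree $n$ that maps $C'$ into $C$. So it is defined over $\mathbf Q$. It commutes with $w$, which normalizes $R_n$. If $y$ occurs in $\mathcal T_nx$, then
$$\delta(E_x,E_y)\le n,\qquad\delta(E_{wx},E_{wy})\le n.\tag{14}$$

A set of coset representatives consists of the matrices $s\begin{pmatrix}a&b\\0&e\end{pmatrix}$, where $ae=n$, $0\le b<e$, and $s\in\Gamma_0(N)\backslash\Gamma_0(N/(a,N))$. Writing $\sigma_0$ for the divisor function, we get
$$\deg\mathcal T_n\le n\,\sigma_0(n)\,\psi/N.\tag{15}$$

**Proposition 11.** For every $D\in J(\mathbf Q)\otimes\mathbf R$ and every $\Lambda>0$,
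$$\sum_{n\ge1}\frac{e^{-2\pi n/\Lambda}}n\,\mathcal T_nD=\sum_{n\ge1}\frac{e^{-2\pi n\Lambda/N}}n\,\mathcal T_nwD.$$

*Proof.* Let $t\in\mathrm{End}_{\mathbf Q}(J)\otimes\mathbf R$ be the difference of the two operators, and put $\mathcal S=S_2(\Gamma_0(N))$. For $f\in\mathcal S$, the representatives above give
$$a_m(\mathcal T_nf)=\sum_{a\mid(m,n)}a\cdot a_{mn/a^2}\big(\mathrm{Tr}^N_{N/(a,N)}f\big).$$
This is symmetric in $m$ and $n$. Hence $\Theta f=\sum_n\mathcal T_nf\otimes q^n$ is a symmetric element of $\mathcal S\otimes\mathcal S$. We have $(w\otimes1)\Theta f=\Theta(wf)$, so by symmetry $(1\otimes w)\Theta f=\Theta(wf)$.

For $g\in\mathcal S$, splitting the Mellin integral at $i/\Lambda$ gives
$$L(g,1)=\sum_n\frac{a_n(g)}ne^{-2\pi n/\Lambda}-\sum_n\frac{a_n(wg)}ne^{-2\pi n\Lambda/N}.$$
Therefore $tf=(1\otimes L(\cdot,1))\Theta f$.

For a newform $g$ of level dividing $N$, let $\mathcal S_g\subset\mathcal S$ be the span of the forms $g(c\tau)$ that lie in $\mathcal S$. The operator $\mathcal T_n$ commutes with the Hecke operators at primes not dividing $nN$. By strong multiplicity one, it preserves $\mathcal S_g$. By symmetry, $\Theta\mathcal S_g\subset\mathcal S_g\otimes\mathcal S_g$. So $t$ kills $\mathcal S_g$ whenever $L(g,1)=0$.

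By Kolyvagin–Logachev [KL] and Kato [Ka, Cor. 14.3], the abelian variety attached to $g$ has finitely many rational points if $L(g,1)\ne0$. So $t$ kills the cotangent space of every isotypic factor of $J$ of positive rank. The real endomorphism algebra of such a factor over $\mathbf Q$ acts faithfully on its cotangent space. Hence $t$ vanishes on these factors, and $tD=0$. ∎

## 7. Proof of Theorem 3

Put $\Lambda=C_1d\log N$ and $T=\Lambda^6$, where $C_1$ is a large absolute constant. We take $A$ large in terms of $C_1$, so that in particular $B^{1/3}>\Lambda^2T^{A_1}$.

Suppose no $\sigma$ satisfies the conclusion. Taking $\sigma=1$ shows that $N>B$. Thus $N$ is large and $d\le N^{1/A}$.

Let $x\in X(K)$ represent $\phi$, and put $h=h(x)$. The isogeny estimate of Masser and Wüstholz, in the form proved by Gaudron and Rémond [GR], states that
$$N=\delta(E,E')\le10^7d^2\big(\max(h_F(E),985)+4\log d\big)^2.$$
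The Faltings height satisfies $h_F(E)\le h/12+O(1)$. Hence $h\ge N^{1/3}$, and Corollary 10 gives $\langle x,x\rangle\ge h/20$.

Let $x_1,\dots,x_{d'}$ be the conjugates of $x$, where $d'\le d$. Apply Proposition 11 to $\sum_i[x_i]$ and pair with $x$:
$$\sum_{i,n}\frac{e^{-2\pi n/\Lambda}}n\sum_{y\in\mathcal T_nx_i}\langle x,y\rangle=\sum_{i,n}\frac{e^{-2\pi n\Lambda/N}}n\sum_{y\in\mathcal T_nwx_i}\langle x,y\rangle.\tag{16}$$
By Lemma 4, for every $y$ here, both $h(y)$ and $h(wy)$ equal $h+O(\log nN)$.

**The left side.** The terms with $y=x$ are positive, and they include $e^{-2\pi/\Lambda}\langle x,x\rangle$.

Consider a term with $y\ne x$ and $n\le\Lambda^2$, and write $x_i=x^\sigma$. If both $\delta(E_x,E_{wy})$ and $\delta(E_{wx},E_y)$ were at most $T^{A_1}$, then (14) would show that $\sigma$ satisfies the theorem. So Proposition 9 applies with $H=h$, and $\langle x,y\rangle\ge-h/T$. By (15), these terms have total weight $O(\Lambda^4)$.

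For $y\ne x$ and $n>\Lambda^2$, formulas (2) and (5) give $\langle x,y\rangle\ge-O(h+\log n)$. Because of the exponential weight, these terms contribute at least $-O(h/\Lambda)$.

The left side of (16) is therefore at least
$$e^{-2\pi/\Lambda}\langle x,x\rangle-O(h/\Lambda).$$

**The right side.** By (4) and (15), the terms with $y\ne x$ contribute at most
$$O\Big(\frac dN\sum_n\sigma_0(n)(h+\log n)\,e^{-2\pi n\Lambda/N}\Big)=O\Big(\frac{dh\log N}{\Lambda}\Big)=O(h/C_1).$$

Now fix $i$ and consider the terms with $y=x$, if there are any. Choose periods $\tau'$ of $wx_i$ and $\tau$ of $x$. These terms correspond to the matrices $\gamma\in\bigcup_nR_n$ with $\gamma\tau'=\tau$, taken up to sign. Since $x$ is non-CM, these matrices are the nonzero integer multiples of a single matrix, of determinant $n_i$ say. By (14) and our assumption, $n_i>B$. So these terms have total weight at most $\zeta(2)/B$.

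The right side of (16) is therefore at most
$$\frac{2d}B\langle x,x\rangle+O(h/C_1).$$

Comparing the two sides gives $\langle x,x\rangle\ll h/C_1$, with an absolute implied constant. For large $C_1$ this contradicts $\langle x,x\rangle\ge h/20$. ∎

## References

[B] N. Billerey, *Critères d'irréductibilité pour les représentations des courbes elliptiques*, Int. J. Number Theory 7 (2011).

[BD] B. Banwait, M. Derickx, *Towards strong uniformity for isogenies of prime degree*, arXiv:2302.08350.

[BP] Yu. Bilu, P. Parent, *Serre's uniformity problem in the split Cartan case*, Ann. of Math. 173 (2011).

[CP] P. Clark, P. Pollack, *Pursuing polynomial bounds on torsion*, Israel J. Math. 227 (2018).

[D] P. Deligne, *Théorie de Hodge II*, Publ. Math. IHÉS 40 (1971).

[DKSS] M. Derickx, S. Kamienny, W. Stein, M. Stoll, *Torsion points on elliptic curves over number fields of small degree*, arXiv:1707.00364.

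[Ge] T. Genao, *Polynomial bounds on torsion from a fixed geometric isogeny class of elliptic curves*, J. Théor. Nombres Bordeaux 36 (2024).

[GR] É. Gaudron, G. Rémond, *Théorème des périodes et degrés minimaux d'isogénies*, Comment. Math. Helv. 89 (2014).

[HS] M. Hindry, J. Silverman, *Sur le nombre de points de torsion rationnels sur une courbe elliptique*, C. R. Acad. Sci. Paris 329 (1999).

[Ka] K. Kato, *p-adic Hodge theory and values of zeta functions of modular forms*, Astérisque 295 (2004).

[KL] V. Kolyvagin, D. Logachev, *Finiteness of the Shafarevich–Tate group and the group of rational points for some modular abelian varieties*, Leningrad Math. J. 1 (1990).

[KPS] T. Krick, L. M. Pardo, M. Sombra, *Sharp estimates for the arithmetic Nullstellensatz*, Duke Math. J. 109 (2001).

[LV] E. Larson, D. Vaintrob, *Determinants of subquotients of Galois representations associated to abelian varieties*, arXiv:1110.0255.

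[Ma] B. Mazur, *Rational isogenies of prime degree*, Invent. Math. 44 (1978).

[Me] L. Merel, *Bornes pour la torsion des courbes elliptiques sur les corps de nombres*, Invent. Math. 124 (1996).

[Mo] F. Momose, *Isogenies of prime degree over number fields*, Compositio Math. 97 (1995).

[Mu] D. Mumford, *A remark on Mordell's conjecture*, Amer. J. Math. 87 (1965).

[P1] P. Parent, *Bornes effectives pour la torsion des courbes elliptiques sur les corps de nombres*, J. reine angew. Math. 506 (1999).

[P2] P. Parent, with an appendix by P. Autissier, *Heights on squares of modular curves*, arXiv:1606.09553.

[S] A. Selberg, *On the estimation of Fourier coefficients of modular forms*, Proc. Sympos. Pure Math. 8 (1965).

[Th] A. Thuillier, *Théorie du potentiel sur les courbes en géométrie analytique non archimédienne*, thesis, Rennes (2005).

[Tu] G. Ţurcaş, *On Serre's uniformity question and the Bombieri–Lang conjecture*, arXiv:2612.13015.

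[Y] J. W. Yap, *A new proof of Merel's uniform boundedness theorem*, arXiv:2611.39721.

[Z] S. Zhang, *Admissible pairing on a curve*, Invent. Math. 112 (1993).
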